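\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mM}{\mathcal M}
\newcommand{\mN}{\mathcal N}
\newcommand{\mR}{\mathcal R}
\newcommand{\mW}{\mathcal W}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\mH}{\mathcal H}
\newcommand{\mG}{\mathcal G}
\newcommand{\fb}{\mathfrak b}
\newcommand{\bx}{\mathbf x}
\newcommand{\bd}{\mathbf d}
\newcommand{\tm}{\mathtt m}
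\newcommand{\te}{\mathtt e}
\newcommand{\tp}{\mathtt p}
\newcommand{\Ham}{\mathsf H}
\newcommand{\Rot}{\mathsf R}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{{\bf Analytic quasi-periodic Euler flows in 3D\\ without external force}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We construct real-analytic, finite-energy, time-quasi-periodic solutions of the unforced incompressible Euler equation on $\R^2\times\T$, with arbitrarily many frequencies. They are nonlinear superpositions of helical Kelvin waves on a columnar vortex. The proof is a Nash-Moser scheme in Lagrangian variables. It needs no Melnikov condition and applies to every Diophantine frequency vector in an open set.

\tableofcontents

\section{Introduction}

This paper concerns the incompressible Euler equation with no external force,
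\begin{equation}\label{euler}
\pa_t U+U\cdot\nabla U+\nabla p=0,\qquad \dv U=0,\qquad x=(x',x_3)\in\R^2\times\T,
\end{equation}
where $\T:=\R/2\pi\Z$. We seek solutions $U(\om t,x)$, where $U(\ph,x)$ is defined for $\ph\in\T^\nu$ and $\om\in\R^\nu$ is \emph{Diophantine}: for some $\gamma>0$ and some integer $\tau\ge1$,
\[
|\om\cdot\ell|\ge\gamma|\ell|^{-\tau}\qquad\forall\,\ell\in\Z^\nu\setminus\{0\}.
\]
Our solutions bifurcate from columnar vortices. Write $y^\bot:=(-y_2,y_1)$ for $y\in\R^2$, let $\vartheta$ be the polar angle of $x'$, and set
\[
\xi:=(x'^\bot,1),\qquad s:=\tfrac12|x'|^2,\qquad w(s):=(1+2s)^{-1}.
\]
For every function $J(s)$, the field $U_J:=Jw\,\xi$ is a steady solution. Its streamlines are helices of a common pitch, and $J=U_J\cdot\xi$ is its \emph{swirl}. We call \emph{profile} a function
\begin{equation}\label{profile}
J(s)=\frac1{1+2\kappa s}+Q(s),\qquad 0<\kappa<1,\qquad Q\in\mG:=(1+2s)\,e^{-s}\,\R[s],
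\end{equation}
where $\R[s]$ is the space of real polynomials. Then $U_J$ is analytic and decays like $|x'|^{-3}$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $N$ there exist an integer $\nu\ge N$, positive integers $m_1,\dots,m_\nu$ and a nonempty open set $\Omega\subset\R^\nu$ with the following property. For every Diophantine $\om\in\Omega$ there are a profile $J$, a number $\e_0>0$ and, for each $\e\in(0,\e_0)$, real-analytic functions $U_\e,p_\e$ on $\T^\nu\times\R^2\times\T$, with $p_\e$ bounded, such that:

$(i)$ $(U_\e,p_\e)(\ph+\om t,x)$ solves \eqref{euler} for every $\ph\in\T^\nu$;

$(ii)$ for every $k\ge0$, the map $\ph\mapsto U_\e(\ph,\cdot)$ is a smooth embedding of $\T^\nu$ into $H^k(\R^2\times\T)$;

$(iii)$ for a profile $J_\e=J+O(\e)$ one has, in $C^1(\T^\nu,H^k)$,
\[
U_\e=U_{J_\e}+\e\sum_{j=1}^\nu\mathrm{Re}\,(e^{\ii\ph_j}V_j)+O(\e^2).
\]
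Here $V_j\neq0$, the cylindrical components of $V_j$ are radial functions times $e^{\ii m_j(\vartheta-x_3)}$, and $e^{\ii\om_jt}V_j$ solves the Euler equation linearized at $U_J$.
\end{theorem}

By $(ii)$, these solutions have finite energy and their orbits are dense in a torus of dimension exactly $\nu$. The first-order amplitudes can be prescribed: each $V_j$ may be replaced by any nonzero multiple of it, with a different $\e_0$.

Theorem \ref{thm:main} follows from a KAM theorem in Lagrangian variables, which we state next. We work with flows invariant under the screw motions generated by $\xi$. The orbits of these motions form a plane, with coordinate $\Rot_{-x_3}x'$, where $\Rot_\alpha$ is the rotation by the angle $\alpha$. Let $X(\om t,y)$ be the position in this plane of the particles with label $y\in\R^2$, so that $X(\ph,\cdot)$ preserves area. From now on $s:=|y|^2/2$, $b$ is the polar angle of $y$, and a prime denotes $d/ds$. Each particle conserves its swirl, which we prescribe to be $J(s)$. With $D:=\om\cdot\pa_\ph$ and $w_X:=(1+|X|^2)^{-1}$, define a function $G$ and two $1$-forms in $y$ by
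\begin{equation}\label{defR}
G:=w_X(X^\bot\cdot DX-J),\qquad \varpi:=(DX-GX^\bot)\cdot dX,\qquad R(X,J):=D\varpi+G\,dJ .
\end{equation}
We show in Section \ref{sec:proof} that $X$ yields a solution of \eqref{euler} whenever $R(X,J)$ is closed. The map $X=y$ corresponds to $U_J$.

Let $\Ham_\chi:=(\pa_2\chi,-\pa_1\chi)$. For $X=y+\e\Ham_\chi$ with $\chi=\psi(s)e^{\ii(\sigma t+mb)}$, the equation $dR=0$ reads, to first order in $\e$,
\begin{equation}\label{defP}
P(\sigma,m)\psi:=\sigma^2\Big(-(2sw\psi')'+\frac{m^2}{2s}\psi\Big)-\sigma m\beta\psi+m^2S\psi=0,\qquad \beta:=(Jw')',\quad S:=JJ'w' .
\end{equation}
Let $\mH$ be the Hilbert space of functions on $(0,\infty)$ for which $l_1(\psi)$ is finite, where
\[
l_m(\psi):=\int_0^\infty\Big(2sw|\psi'|^2+\frac{m^2}{2s}|\psi|^2\Big)ds .
\]
We regard $P(\sigma,m)$ as an operator $\mH\to\mH^*$, and we write $\la f,\psi\ra:=\int_0^\infty f\psi\,ds$.

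\begin{definition}\label{def:nondeg}
A profile is \emph{admissible} if $S/w^5$ and $\beta/w^4$ are bounded below on $[0,\infty)$ by a positive constant. A \emph{Kelvin wave} of $J$ is a pair $(m,\sigma)$, with $m\ge1$ an integer and $\sigma\in\R$, such that $P(\sigma,m)\psi=0$ for some real $\psi\in\mH\setminus\{0\}$. It is \emph{simple} if $\la\pa_\sigma P\,\psi,\psi\ra\ne0$.

An admissible profile has finitely many Kelvin waves (Lemma \ref{lem:kelvin}). We list all of them as $(m_j,\om_j)$, $1\le j\le\nu$, with eigenfunctions $\psi_j$. The profile is \emph{non-degenerate} if $\nu\ge3$, all its waves are simple, and there are $Q_1,\dots,Q_\nu\in\mG$ such that, along the family $J_\mu:=J+\sum_i\mu_iQ_i$, the matrix
\begin{equation}\label{jac}
\pa_{\mu_i}\om_j=-\frac{\la\pa_{\mu_i}P\,\psi_j,\psi_j\ra}{\la\pa_\sigma P\,\psi_j,\psi_j\ra},\qquad P=P(\om_j,m_j),
\end{equation}
is invertible at $\mu=0$.
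\end{definition}

The norms and the symmetry in the next statement are defined in Section \ref{sec:norms}.

\begin{theorem}\label{thm:kam}
Let $J$ be a non-degenerate profile whose frequency vector $\om=(\om_1,\dots,\om_\nu)$ is Diophantine. Fix the $\psi_j$, with any normalization, and set
\[
\theta_j:=\ph_j+m_jb,\qquad \eta_0:=\sum_j\Ham_{\psi_j\sin\theta_j}.
\]
There are $\rho,C,\e_0>0$ such that for every $\e\in(0,\e_0)$ there exist $\mu\in\R^\nu$ and a symmetric area-preserving map $X=y+\e u(\ph,y)$ for which $R(X,J_\mu)$ is closed and $\|u-\eta_0\|_{\rho,0}+|\mu|\le C\e$.
\end{theorem}

\begin{proposition}\label{prop:profiles}
For every $N$ there is a non-degenerate profile with at least $N$ Kelvin waves.
\end{proposition}

\medskip\noindent
\emph{Related literature: Euler equations.}
Our starting point is the work of Baldi and Montalto \cite{BM}, who used KAM methods to find quasi-periodic solutions on $\T^3$ near a constant field, driven by a small quasi-periodic force. They single out the unforced equation as especially difficult, because the dispersion relation at a constant field is linear and normal forms give no information.

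Without force, smooth quasi-periodic solutions with any number of frequencies were found by Crouseilles and Faou \cite{CF} on $\T^2$, and by Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} on $\T^3$ and in even dimensions. Franzoi and Montalto \cite{FM} obtained almost-periodic ones. These constructions insert compactly supported steady flows, such as Gavrilov's \cite{Gav}, in regions where a shear flow is constant. The pieces do not interact, no small divisors occur, and the solutions cannot be analytic. Explicit analytic solutions with one or two frequencies are given in \cite{GMN,HP}.

KAM methods have been applied to the unforced equation to construct quasi-periodic planar vortex patches \cite{BHM}, time-periodic leapfrogging rings \cite{GHH}, and steady, spatially quasi-periodic flows in a channel \cite{FMM}. Rigidly rotating helical patches are constructed in \cite{CFLQ}. The linear theory of waves on columnar vortices goes back to Kelvin \cite{Kel}; see \cite{GS}.

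We know of no earlier analytic finite-energy solutions of the unforced equation, on a flat manifold without boundary, having more frequencies than Euclidean and Galilean symmetries provide.

\medskip\noindent
\emph{Related literature: KAM for quasilinear PDEs.}
In \cite{BM}, and in the recent work of Geng and Zhou \cite{GZ} on the autonomous quasi-geostrophic equation on the $\beta$-plane, the linearized operator is reduced to constant coefficients under infinitely many Melnikov conditions. We do not reduce it, but we borrow several other ideas.

Counterterms that fix the frequencies are due to Moser \cite{Mo67}. The use of the tangent fields of the torus in a Lagrangian Newton scheme comes from Moser \cite{Mo88} and Salamon and Zehnder \cite{SZ}. Approximate isotropy is used as in Berti and Bolle \cite{BB}, and the travelling wave symmetry as in \cite{BFM}. De la Llave and Sire \cite{LS} construct tori with finitely many centre directions and no Melnikov conditions; their hyperbolic splitting has a spectral gap, which is not available here. Our estimate of the non-resonant modes is closest in spirit to the work of Nilsson, Wahl\'en and Weber \cite{NWW}. They construct \emph{steady} Euler flows in a slab, with the same Diophantine direction on all invariant tori, from the positivity of a degenerate second variation.

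\subsection{Description of the strategy}

Two obstacles stand in the way of smooth quasi-periodic Euler flows. First, the frequencies of the particles usually vary from one streamline to another, so that they resonate with the waves on a dense set of critical layers. Second, the frequencies of the linear waves usually accumulate. We remove both obstacles by the choice of the vortex.

\begin{itemize}
\item{\bf No critical layers.} The vortex $U_J$ is at rest in the plane of helices, and we require every particle to oscillate in that plane with the same frequency $\om$. Thus the material derivative is the constant coefficient operator $D$. The mean vorticity is not prescribed, and it adjusts so as to cancel the drift caused by the waves.

\item{\bf Finitely many waves.} For constant $J$, which is the profile of Gold and Hoyle \cite{GH}, there are infinitely many Kelvin waves. We let $J$ decrease slowly, so that $S>0$. For the vortices $U_J$ this is the centrifugal instability condition of Leibovich and Stewartson \cite{LSt}. It makes $P(\sigma,m)$ coercive outside a compact set of pairs $(m,\sigma)$, so only finitely many waves survive. Their number tends to infinity as $\kappa\to0$.

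\item{\bf The linearized operator.} Coercivity controls only $D\eta$ and the radial component of a displacement $\eta$. By Lemma \ref{lem:lin}, the linearized operator at an approximate solution involves only these two quantities. Hence its variable coefficients can be treated by a Neumann series.

\item{\bf The resonant modes.} We excite all the surviving waves. The remaining near-resonances are then tangential to the torus. We handle them by adding multiples of the tangent fields, at the cost of inverting $D$.

\item{\bf The frequencies.} The swirl profile supplies the counterterms. To see that it moves all the frequencies independently, we continue the eigenfunctions to the singular point $s=-1/2$, where their Frobenius exponents are distinct.
\end{itemize}

We close with what is not proved. The method relies on helical symmetry and does not apply to $\T^3$. The number $\nu$ is arbitrarily large, but it is not prescribed. We make no claim of stability; since $S>0$, we expect the tori to be unstable.

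\section{Norms and symmetries}\label{sec:norms}

In Sections \ref{sec:norms}--\ref{sec:NM} we fix $J,Q_i,\psi_j,\om$ as in Theorem \ref{thm:kam}.

\medskip\noindent
{\bf Notations.} Constants, including those implicit in $\lesssim$, depend only on these data. The operators $d$, $\nabla$, $\curl$ act in $y$. We have $ds=y\cdot dy$ and $\vol:=dy_1\wedge dy_2=ds\wedge db$. For a vector field $\eta$ we write $\eta^s:=y\cdot\eta$, and $\iota_\eta$ is the contraction with $\eta$. Then
\[
\iota_{\Ham_\chi}\vol=d\chi,\qquad \Ham_\chi^s=\pa_b\chi,\qquad db(\Ham_\chi)=-\pa_s\chi,\qquad \int F(\Ham_\chi)\,dy=\int\chi\curl F\,dy,
\]
the last identity holding for a $1$-form $F$ and decaying $\chi$. We write $F\equiv F'$ if $F-F'$ is closed. A closed form of polynomial growth integrates to zero against any exponentially decaying divergence-free field. The mean of $f$ in $\ph$ is $\bar f$. The operator $D^{-1}$ annihilates the mean and divides the other Fourier coefficients by $\ii\om\cdot\ell$.

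\subsection{Function spaces}

For $f=\sum_\ell f_\ell(y)e^{\ii\ell\cdot\ph}$ and $\la y\ra:=w^{-1/2}$, define
\[
|f|_{\rho,k}:=\sum_{\ell,\alpha}e^{\rho|\ell|}\frac{\rho^{|\alpha|}}{\alpha!}\big\|\la y\ra^k\pa_y^\alpha f_\ell\big\|_{L^\infty},\qquad
\|f\|_{\rho,k}:=\sum_{\ell,\alpha}e^{\rho|\ell|}\frac{\rho^{|\alpha|}}{\alpha!}\big\|\la y\ra^ke^{\rho\la y\ra}\pa_y^\alpha f_\ell\big\|_{L^2}.
\]
For tensors we add the norms of the Cartesian components. For functions of $\ph$ alone we write $|f|_\rho:=|f|_{\rho,0}$. We also use the stronger norm
\[
\|f\|^*_\rho:=\sum_{|\alpha|\le\tau+10}\|\pa^\alpha_{\ph,y}f\|_{\rho,10}.
\]
Cauchy's estimates in the tube $|\mathrm{Im}\,y|<1/4$ give
\begin{equation}\label{symb}
\frac{|\pa_y^\alpha w|+|\pa_y^\alpha J|+|\pa_y^\alpha J'|}{w}+\frac{|\pa_y^\alpha\beta|}{w^4}+\frac{|\pa_y^\alpha S|}{w^5}\lesssim 8^{|\alpha|}\alpha! .
\end{equation}
Likewise $\|Q\|_{\rho,k}<\infty$ for $Q\in\mG$, $\rho\le1/16$ and all $k$. We set $\rho_0:=\rho_1/2$, where $\rho_1\le1/16$ is given by Lemma \ref{lem:analytic}. All radii below lie in $[\rho_0/4,2\rho_0]$.

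\begin{lemma}\label{lem:norms}
$(i)$ $|fg|_{\rho,k+k'}\le|f|_{\rho,k}|g|_{\rho,k'}$ and $\|fg\|_{\rho,k+k'}\le|f|_{\rho,k}\|g\|_{\rho,k'}$.

$(ii)$ $|f|_{\rho,k}\le C_k\sum_{|\alpha|\le2}\|\pa_y^\alpha f\|_{\rho,0}$ for every $k$.

$(iii)$ $\|\nabla_{\ph,y}f\|_{\rho-\delta,k}+\|f\|_{\rho-\delta,k+1}\lesssim\delta^{-1}\|f\|_{\rho,k}$ and $\|D^{-1}f\|_{\rho-\delta,k}\lesssim\delta^{-\tau}\|f\|_{\rho,k}$.

$(iv)$ If $f$ is radial and $k\geq0$, then $|f'|_{\rho,k}\le C_k|\nabla^2f|_{\rho,k}$.
\end{lemma}

\begin{proof}
Item $(i)$ is the Leibniz rule, and $(ii)$ is the Sobolev inequality on unit discs. Item $(iii)$ follows from $(n+1)(\rho-\delta)^n\le\delta^{-1}\rho^{n+1}$ and $t^ne^{-\delta t}\le C_n\delta^{-n}$. For $(iv)$, the identity $\pa_1f=y_1f'$ gives $f'(y)=\int_0^1(\pa_1^2f)(ty_1,y_2)\,dt$. We differentiate this formula and use it where $|y_2|\ge|y_1|$, since there $\la y\ra\le\sqrt2\la(ty_1,y_2)\ra$. Elsewhere we exchange the coordinates.
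\end{proof}

\subsection{Travelling and reversible fields}

Let $\tm:=(m_1,\dots,m_\nu)$. A tensor field $f$ is \emph{travelling} if $\Rot_\alpha^*f(\ph,\cdot)=f(\ph+\alpha\tm,\cdot)$ for all $\alpha$. This means that $f_\ell$ has angular momentum $\tm\cdot\ell$. All fields in Sections \ref{sec:lin}--\ref{sec:NM} are travelling. In particular, their means are rotation invariant. We denote by $\Pi_0$ the projection on the modes with $\tm\cdot\ell=0$. The operator $\pa_b^{-1}$ annihilates these modes and divides the others by $\ii\tm\cdot\ell$.

A field is \emph{even} or \emph{odd} if the pull-back by $(\ph,y_1,y_2)\mapsto(-\ph,y_1,-y_2)$ multiplies it by $1$ or $-1$. The operators $D$, $\pa_{\ph_j}$, $\pa_b$ and $\curl$ reverse parity, and $\vol$ is odd. A map $X(\ph,y)$ is \emph{symmetric} if $X-y$ is a real, even, travelling vector field. Symmetric maps are stable under composition in $y$, and they include the flows of real even travelling fields.

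A rotation invariant $1$-form is the sum of a radial part $a(s)\,ds$ and an azimuthal part $a_1(s)\,y^\bot\cdot dy$. These are its even and odd parts under $y_2\mapsto-y_2$, so they are bounded by the form in all our norms. We denote by $F^\natural$ the azimuthal part of $\Pi_0F$.

\begin{lemma}\label{lem:forms}
Let $F$ be a travelling $1$-form and $\eta$ a divergence-free travelling field.

$(i)$ $F\equiv F^\natural-(\pa_b^{-1}\curl F)\,ds$. If $F$ is closed, or is a multiple of $ds$, then $F^\natural=0$.

$(ii)$ If $F$ is even, then $\bar F$ is closed and $F^\natural$ has zero mean.

$(iii)$ If $m=\tm\cdot\ell\neq0$, then $\eta_\ell=\Ham_\chi$ with $\chi=\eta_\ell^s/(\ii m)$. If $m=0$, then $\eta_\ell$ is azimuthal.
\end{lemma}

\begin{proof}
One has $\curl(f\,ds)=-\pa_bf$ and $\curl(a_1y^\bot\cdot dy)=(2sa_1)'$. A smooth azimuthal form is therefore closed only if it vanishes. This proves $(i)$. An even rotation invariant form independent of $\ph$ is radial, which gives $(ii)$. For $(iii)$, apply Cartan's formula along $\pa_b$ to the closed form $\iota_{\eta_\ell}\vol$. It gives $\ii m\,\iota_{\eta_\ell}\vol=d\eta_\ell^s$. If $m=0$, then $\eta_\ell^s$ is constant, and it vanishes at the origin.
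\end{proof}

\section{The linearized operator}\label{sec:lin}

\subsection{Structure of the linearization}

Let $X$ be symmetric and area-preserving, and let $J$ be any profile. In \eqref{defR}, $G$ and $R$ are even and $\varpi$ is odd. Define
\begin{equation}\label{coef}
\begin{gathered}
g:=|dX|^2-w_X(X^\bot\cdot dX)^2,\qquad \mathcal A:=w_XX^\bot\cdot dX,\qquad \zeta:=D^{-1}G,\\
\fb:=J'(d\zeta-\mathcal A),\qquad q:=\curl\overline{\varpi},\qquad \Sigma:=-J'(\bar G'+w_XJ').
\end{gathered}
\end{equation}
The metric $g$ and the functions $q,\Sigma$ are even, while the $1$-form $\fb$ is odd. The function $q$ is radial and independent of $\ph$. Writing $g\eta:=g(\eta,\cdot)$, we set
\begin{equation}\label{defM}
\mM\eta:=D\big(gD\eta+\eta^s\fb+q\,\iota_\eta\vol\big)-\big(\fb(D\eta)+\Sigma\eta^s\big)ds .
\end{equation}

\begin{lemma}\label{lem:lin}
Let $\delta R[\eta]$ be the derivative of $R(\cdot,J)$ at $X$ in the direction $\eta\cdot\nabla X$. Then
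\[
\delta R[\eta]\equiv\mM\eta+D(\tilde q\,\iota_\eta\vol),\qquad \tilde q:=D^{-1}\curl R .
\]
\end{lemma}

\begin{proof}
The variation of $DX$ is $\eta\cdot\nabla DX+(D\eta)\cdot\nabla X$, and $J$ is not varied. Let $\mathcal L_\eta$ be the Lie derivative. The chain rule gives
\[
\delta\varpi=\mathcal L_\eta\varpi+gD\eta-(\eta\cdot\nabla J)\mathcal A,\qquad
\delta G=\eta\cdot\nabla G+\mathcal A(D\eta)+w_X\,\eta\cdot\nabla J .
\]
We have $D\mathcal L_\eta\varpi=\mathcal L_\eta D\varpi+\mathcal L_{D\eta}\varpi$ and $(\eta\cdot\nabla G)\,dJ\equiv\mathcal L_\eta(G\,dJ)+(\eta\cdot\nabla J)\,dG$. Since $\mathcal L_\eta F\equiv\iota_\eta dF$ for every $1$-form $F$, we obtain
\[
\delta R[\eta]\equiv\iota_\eta dR+\iota_{D\eta}d\varpi+(\eta\cdot\nabla J)\,dG+D\big(gD\eta-(\eta\cdot\nabla J)\mathcal A\big)+\big(\mathcal A(D\eta)+w_X\,\eta\cdot\nabla J\big)dJ .
\]
Now $D(\varpi+\zeta\,dJ)=R-\bar G\,dJ$, and $\bar G\,dJ$ is closed because $\bar G$ is radial. Hence
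\[
d\varpi=(q+\tilde q)\,\vol-d\zeta\wedge dJ,\qquad dR=(D\tilde q)\,\vol,\qquad dG=Dd\zeta+\bar G'ds .
\]
Substituting these identities and $\eta\cdot\nabla J=J'\eta^s$ gives the claim.
\end{proof}

For vector fields $v,\eta$ define
\[
\mN_v:=gDv+v^s\fb+q\,\iota_v\vol-\fb(v)\,ds,\qquad
\mW(v,\eta):=\int\big(g(v,D\eta)-\mN_v(\eta)\big)dy .
\]
Let $a$ be a function of $\ph$ alone. The Leibniz rule and $Dq=0$ give
\begin{align}
\mM(av)&=a\,\mM v+D\big((Da)\,gv\big)+(Da)\,\mN_v,\label{leib}\\
D\mW(v,\eta)&=\int\big((\mM\eta)(v)-(\mM v)(\eta)\big)dy .\label{green}
\end{align}
No integration by parts in $y$ is needed for \eqref{green}. Moreover $\mM v-D\mN_v$ is a multiple of $ds$, so
\begin{equation}\label{circ}
D\mN_v^\natural=(\mM v)^\natural .
\end{equation}

We mark with the index $0$ the objects computed at $X=y$. There $G=-wJ$, $R=-wJ\,dJ$ is closed, and
\[
g_0=|dy|^2-w(y^\bot\cdot dy)^2,\qquad \fb_0=-J'(1-w)\,db,\qquad q_0=(J(1-w))',\qquad \Sigma_0=S .
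\]
One has $g_0(\Ham_\chi,\Ham_{\chi_1})=K\nabla\chi\cdot\nabla\chi_1$, with $K:=w(I+y^\bot\otimes y^\bot)$, and $q_0'-(J'(1-w))'=-\beta$. Therefore
\begin{equation}\label{M0}
-\curl\mM_0\Ham_\chi=D^2\dv(K\nabla\chi)+\beta D\pa_b\chi-S\pa_b^2\chi .
\end{equation}
On $\chi=\psi(s)e^{\ii(\ell\cdot\ph+mb)}$ the right side acts as $P(\om\cdot\ell,m)$, which justifies \eqref{defP}. On an azimuthal rotation invariant field we have $\mM_0\eta\equiv wD^2\eta\cdot dy$.

\subsection{The augmented system}

From now on $X=y+\e u$, and the coefficients \eqref{coef} are computed with $J_\mu$. We must solve $\mR\equiv0$, where
\[
\mR(u,\mu,\e):=\e^{-1}\big(R(y+\e u,J_\mu)-R(y,J_\mu)\big).
\]
This expression extends analytically to $\e=0$. The \emph{unperturbed point} is $(u,\mu,\e)=(\eta_0,0,0)$, and the index $0$ now refers to it. By Lemma \ref{lem:analytic} with zero data, $\psi_je^{\ii m_jb}$ and all its derivatives have finite norms $\|\cdot\|_{\rho,k}$ for $\rho<2\rho_0$ and all $k$.

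The \emph{tangent fields} of the torus are
\[
v_j:=(\nabla X)^{-1}\pa_{\ph_j}u,\qquad v_j^0=\Ham_{\psi_j\cos\theta_j}.
\]
They are odd. Since $\det\nabla X=1$, they are divergence-free and polynomial in $\e$ and the derivatives of $u$. Set $\mN_j:=\mN_{v_j}$ and $n_j:=-\pa_b^{-1}\curl\mN_j$, so that $\mN_j\equiv n_j\,ds+\mN_j^\natural$. Define also
\[
\Xi_j:=\psi_j\sin\theta_j\,ds,\qquad
\Theta_k(\eta,e):=\int\Big(g\Big(v_k,D\eta+\sum_je_jv_j\Big)-n_k\eta^s\Big)dy .
\]
For a small $\delta_0>0$, to be fixed in Proposition \ref{prop:unpert}, let
\[
\mZ:=\{\ell\in\Z^\nu:\ \tm\cdot\ell=0,\ |\om\cdot\ell|\le\delta_0\},
\]
and let $\Pi_\mZ$ be the corresponding Fourier projection. The \emph{augmented system} is
\begin{subequations}\label{sys}
\begin{align}
\mM\eta+\sum_j\big(D(e_j\,gv_j)+e_jn_j\,ds+\lambda_j\Xi_j\big)&\equiv Df+f_0\,ds,\label{sysa}\\
\Pi_\mZ\Theta_k(\eta,e)&=t_k,\label{sysb}\\
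\Pi_\mZ\int\Xi_k(\eta)\,dy&=0,\qquad 1\le k\le\nu.\label{sysc}
\end{align}
\end{subequations}
The unknown is $\bx=(\eta,e,\lambda)$, where $\eta$ is divergence-free with zero mean. The datum is $\bd=(f,f_0,t)$, where $f$ is a $1$-form and $f_0$ a function. The $e_j,\lambda_j,t_j$ are functions of $\ph$ with Fourier support in $\mZ$. We use the complete norms
\[
\|\bx\|_\rho:=\|D\eta\|_{\rho,-5}+\|\eta^s\|_{\rho,-5}+|e|_\rho+|\lambda|_\rho,\qquad
\|\bd\|_\rho:=\|f\|_{\rho,5}+\|f_0\|_{\rho,5}+|t|_\rho .
\]

To an even $1$-form $F$ we associate the datum
\begin{equation}\label{datum}
\bd(F):=\Big(-D^{-1}F,\ 0,\ \Big(-\Pi_\mZ D^{-1}\!\int F(v_k)\,dy\Big)_k\Big).
\end{equation}
By Lemma \ref{lem:forms}$(ii)$, the right side of \eqref{sysa} is then $\equiv-F$. Finally, we put $F_i:=\pa_{\mu_i}\mR$.

\section{Inversion at the columnar vortex}\label{sec:unpert}

Let $E(\psi):=\sigma^2l_m(\psi)+m^2\int_0^\infty S|\psi|^2ds$. For $\sigma\neq0$ and $m\ne0$, $E^{1/2}$ is a norm on $\mH$. Note that $P(-\sigma,-m)=P(\sigma,m)$.

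\begin{lemma}\label{lem:kelvin}
Let $J$ be any admissible profile, and let $m\ge1$.

$(i)$ There are $M,c_0>0$ such that $P(\sigma,m)\ge\frac12E$ as quadratic forms whenever $m\ge M$ or $\sigma/m\notin[c_0,c_0^{-1}]$. These constants are uniform under small perturbations of $J$ in a finite-dimensional subspace of $\mG$.

$(ii)$ There are finitely many Kelvin waves $(m_j,\om_j)$. They satisfy $\om_j>0$, and each kernel is one-dimensional.

$(iii)$ Let $\delta_0>0$. Suppose that $\sigma\ne0$ and that $|\sigma-\om_j|\ge\delta_0$ whenever $m_j=m$. Then $P(\sigma,m)$ is invertible, and its inverse is bounded from the dual norm of $E^{1/2}$ to $E^{1/2}$, uniformly in $\sigma$ and $m$.
\end{lemma}

\begin{proof}
$(i)$ With $c:=\sigma/m$, it suffices to have $c\beta\le\frac12\big(c^2m^2/(2s)+S\big)$ pointwise. This is clear for $c\le0$. The right side is at least $|c|m(S/2s)^{1/2}\gtrsim|c|mw^3$, while $\beta\lesssim w^4$. So the inequality holds if $m\ge M$ or $s\ge s_0$, for suitable $M,s_0$. On $(0,s_0]$, both $S$ and $1/(2s)$ are bounded below, and the inequality holds when $c$ is small or large.

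$(ii)$ Since $s\beta$ and $sS$ vanish at $0$ and at $\infty$, multiplication by $\beta$ and by $S$ is compact from $\mH$ to $\mH^*$. Thus $P(\sigma,m)$, $\sigma>0$, is an analytic family of Fredholm operators of index zero, invertible for large $\sigma$. Its singular points are isolated, and by $(i)$ there are finitely many in all. The Frobenius exponents of \eqref{defP} at $s=0$ are $\pm m/2$, and only $m/2$ is allowed in $\mH$. So each kernel is one-dimensional.

$(iii)$ Use $(i)$ and the Lax-Milgram lemma outside a compact set of pairs $(m,\sigma)$, and the continuity of the inverse on that set.
\end{proof}

\begin{proposition}\label{prop:unpert}
For $\delta_0$ small enough, at the unperturbed point the system \eqref{sys} has a unique solution for every datum, and $\|\bx\|_\rho\lesssim\|\bd\|_\rho$ for $\rho\in[\rho_0/4,\rho_0]$. For the datum $\bd(F_i)$ one has $\bar e_j=\pa_{\mu_i}\om_j$.
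\end{proposition}

\begin{proof}
Let $\te_j$ be the basis vectors of $\Z^\nu$. We require $2\delta_0<\om_j$ for all $j$, and $2\delta_0<|\om_j-\om_k|$ whenever $j\ne k$ and $m_j=m_k$. Then the $2\nu$ sets $\mZ\pm\te_j$ are pairwise disjoint. The unknowns $e_j,\lambda_j$ enter \eqref{sysa} only on the modes $\mZ\pm\te_j$. Equations \eqref{sysb} and \eqref{sysc} with index $j$ involve only these modes of $\eta$, together with $e_j$. So the system splits into blocks of three types.

\smallskip\noindent
{\sc Modes with $\tm\cdot\ell=0$.} For $\ell=0$ both sides of \eqref{sysa} are closed. For $\ell\neq0$ the field $\eta_\ell$ is azimuthal, and the equation is $\ii(\om\cdot\ell)\,\eta_\ell\cdot dy=w^{-1}f_\ell^\natural$. This gives the required bound.

\smallskip\noindent
{\sc Non-resonant modes.} Let $m:=\tm\cdot\ell\ne0$ and $\sigma:=\om\cdot\ell$, and suppose that $\ell$ lies in none of the sets $\mZ\pm\te_j$. Write $\eta_\ell=\Ham_\chi$ with $\chi=\psi e^{\ii mb}$. By \eqref{M0}, the equation is
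\begin{equation}\label{mode}
-\sigma^2\dv(K\nabla\chi)-\sigma m\beta\chi+m^2S\chi=-\ii\sigma\curl f_\ell+\ii mf_{0,\ell}.
\end{equation}
Since $K\ge wI$ and $S\gtrsim w^5$, the right side has dual norm $\lesssim\|f_\ell\|_{\rho,1}+\|f_{0,\ell}\|_{\rho,5}$. Lemma \ref{lem:kelvin}$(iii)$ gives a unique solution with the same bound on $E(\psi)^{1/2}$. Lemma \ref{lem:analytic} then bounds $|\sigma|\|\eta_\ell\|_{\rho,-5}+\|\eta^s_\ell\|_{\rho,-5}$, uniformly in $\ell$.

\smallskip\noindent
{\sc Resonant modes.} Fix $j$ and $\ell\in\mZ$, and now put $\sigma:=\om\cdot\ell$. Write $\psi:=\psi_j$ and $P_j(\sigma):=P(\om_j+\sigma,m_j)$. The unknowns are the $\ell$-th Fourier coefficients $e,\lambda$ of $e_j,\lambda_j$, and the functions $\chi_\pm\in\mH$ in the stream function $\sum_\pm\chi_\pm(s)e^{\ii(\ell\cdot\ph\pm\theta_j)}$. We claim that the block is
\begin{equation}\label{block}
\begin{gathered}
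P_j(\pm\sigma)\chi_\pm+eB_\pm(\sigma)+\tfrac12\lambda m_j\psi=h_\pm,\\
-2\pi\sum_\pm\la B_\pm(\sigma),\chi_\pm\ra+\pi\,l_{m_j}(\psi)\,e=t,\qquad \la\psi,\chi_++\chi_-\ra=0 .
\end{gathered}
\end{equation}
Here $h_\pm\in\mH^*$ are the radial factors of the right sides of \eqref{mode} at $\ell\pm\te_j$, $t$ is the $\ell$-th coefficient of $t_j$, and
\[
B_\pm(\sigma):=\frac{(P_j(\pm\sigma)-P_j(0))\psi}{2\ii\sigma},\qquad B_\pm(0)=\pm\frac1{2\ii}\pa_\sigma P_j(0)\psi .
\]

Only the two entries containing $B_\pm$ need an explanation. We have $\mM_0v_j^0\equiv0$ and $\mN_j^0\equiv n_j^0\,ds$. For $\ell\ne0$, formula \eqref{leib} with $a=e^{\ii\ell\cdot\ph}/(\ii\sigma)$, together with \eqref{M0}, gives the coefficient of $e$ in the first line. Also $\Theta_j(\eta,0)=\mW_0(v_j^0,\eta)$, so \eqref{green} gives
\[
\ii\sigma\,\Theta_j(\eta,0)=-\pi\sum_\pm\la P_j(\pm\sigma)\psi,\chi_\pm\ra\,e^{\ii\ell\cdot\ph}.
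\]
By their definitions, both entries are affine functions of $\sigma$ with coefficients independent of $\ell$. The set $\mZ$ is infinite because $\nu\ge3$. Hence the formulas hold at $\ell=0$ too.

The operator in \eqref{block} is Fredholm of index zero and depends continuously on $\sigma$. At $\sigma=0$, pairing the first line with $\psi$ gives
\begin{equation}\label{paired}
\pm\frac{e}{2\ii}\la\pa_\sigma P_j(0)\psi,\psi\ra+\frac{\lambda m_j}2\la\psi,\psi\ra=\la h_\pm,\psi\ra .
\end{equation}
Suppose that the data vanish. Since the wave is simple, \eqref{paired} gives $e=\lambda=0$, and so $\chi_\pm=z_\pm\psi$ for two numbers $z_\pm$. The last two equations in \eqref{block} give $z_+=z_-$ and $z_+=-z_-$. Thus the block is invertible at $\sigma=0$. It is therefore uniformly invertible for $|\sigma|\le\delta_0$, if $\delta_0$ is small.

This bounds $e,\lambda$ and the $\mH$-norms of $\chi_\pm$. We move the terms with $e,\lambda$ to the right side of \eqref{sysa} and apply Lemma \ref{lem:analytic} as before. The weights $e^{\rho|\ell\pm\te_j|}$ and $e^{\rho|\ell|}$ are comparable, so summing over all blocks proves the estimate.

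\smallskip
Finally, by Lemma \ref{lem:lin} and \eqref{M0}, at the unperturbed point $-\curl F_i=\sum_j(\pa_{\mu_i}P_j(0)\psi_j)\sin\theta_j$. For the datum $\bd(F_i)$ and $\ell=0$ we therefore have $h_\pm=\mp\pa_{\mu_i}P_j(0)\psi/(2\ii)$. Subtracting the two equations \eqref{paired} and using \eqref{jac}, we get $\bar e_j=\pa_{\mu_i}\om_j$.
\end{proof}

\section{Inversion at an approximate solution}\label{sec:inv}

In this section we assume the following ansatz, which will be verified along the iteration. The map $X=y+\e u$ is symmetric and area-preserving, $\rho\in[\rho_0/2,\rho_0]$, and
\begin{equation}\label{ansatz}
\e+|\mu|+\|u-\eta_0\|^*_\rho\le\kappa_0
\end{equation}
for a small constant $\kappa_0$. Our norms increase with the radius, so \eqref{ansatz} also holds at all radii in $[\rho/2,\rho]$.

\subsection{Solution of the augmented system}

\begin{lemma}\label{lem:coef}
Denote by $[\,\cdot\,]$ the difference between a quantity and its value at the unperturbed point. For $\rho'\in[\rho/2,\rho]$,
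\begin{gather*}
|[g]|_{\rho',11}+|[\fb]|_{\rho',11}+|[\Sigma]|_{\rho',11}+|[q]|_{\rho',11}+|[q]'|_{\rho',11}\lesssim\kappa_0,\\
\|[v_j]\|_{\rho',5}+\|[gv_j]\|_{\rho',5}+\|[n_j]\|_{\rho',5}+\|[F_i]\|_{\rho',5}+\|[\bd(F_i)]\|_{\rho'}\lesssim\kappa_0 .
\end{gather*}
Moreover, consider $\mR$ as a function of $(u,\mu,\e)$ on the set $\|u-\eta_0\|^*_{\rho'}\le2$, $|\mu|\le2$, $0\le\e\le\kappa_0$, with values in the space with norm $\|\cdot\|_{\rho',0}$. It has uniformly bounded first and second derivatives there.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:norms}$(i)$, $(ii)$, the series $w_X=w\sum_{n\ge0}\big(-w(2\e\,y\cdot u+\e^2|u|^2)\big)^n$ converges in $|\cdot|_{\rho',2}$. Every quantity in the statement is obtained from $y$, $w_X$, $J_\mu$, $J_\mu'$, $Q_i$ and $u$ by products, derivatives, means, integration in $y$, $\pa_b^{-1}$, and at most one application of $D^{-1}$.

By the Diophantine condition, $D^{-1}$ costs $\tau$ derivatives in $\ph$. By Lemma \ref{lem:norms}$(iv)$, the radial derivatives of $\bar G$ and $q$ cost two derivatives in $y$. Lemma \ref{lem:norms}$(ii)$ costs two more, and it provides every polynomial weight. In total, at most $\tau+6$ derivatives fall on $u$. Each difference is a sum of products containing a factor $\e u$, $u-\eta_0$ or $\mu_iQ_i$, possibly differentiated. Thus \eqref{symb} and \eqref{ansatz} give the estimates.

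The last assertion follows in the same way from $\mR=\int_0^1\pa_XR(y+t\e u,J_\mu)[u]\,dt$. Here $R$ is polynomial in $\mu$ and involves two derivatives of $X$.
\end{proof}

\begin{proposition}\label{prop:sys}
If $\kappa_0$ is small, there is a linear map $\bd\mapsto\bx$, independent of the radius, which solves \eqref{sys} and satisfies $\|\bx\|_{\rho'}\lesssim\|\bd\|_{\rho'}$ for $\rho'\in[\rho/2,\rho]$. If $F$ is real and even, the solution for $\bd(F)$ is real, with $\eta,e$ even and $\lambda$ odd. For the datum $\bd(F_i)$ one has $|\bar e_j-\pa_{\mu_i}\om_j|\lesssim\kappa_0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:forms}$(iii)$, $[q]\,\iota_{D\eta}\vol\equiv-[q]'\,\pa_b^{-1}(y\cdot D\eta)\,ds$. Indeed, on the modes with $\tm\cdot\ell=0$ the left side is a radial function times $ds$, hence closed. Therefore
\[
\mM\eta-\mM_0\eta\equiv D\big([g]D\eta+\eta^s[\fb]\big)-\big([\fb](D\eta)+[\Sigma]\eta^s+[q]'\,\pa_b^{-1}(y\cdot D\eta)\big)ds .
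\]
This has the form $Df+f_0\,ds$, where $f,f_0$ involve only $D\eta$ and $\eta^s$. The remaining differences in \eqref{sysa} contribute $\sum_je_j[gv_j]$ to $f$ and $\sum_je_j[n_j]$ to $f_0$. The difference in \eqref{sysb} is bounded by the Cauchy-Schwarz inequality, and \eqref{sysc} is unchanged.

Thus \eqref{sys} is the unperturbed system with datum $\bd-\mathcal K\bx$, and Lemma \ref{lem:coef} gives $\|\mathcal K\bx\|_{\rho'}\lesssim\kappa_0\|\bx\|_{\rho'}$. We solve it by Proposition \ref{prop:unpert} and a Neumann series. The operator $\mathcal K$ respects reality and parity. So does the unperturbed solution operator, by uniqueness. The last assertion follows from Proposition \ref{prop:unpert} and the bound on $[\bd(F_i)]$.
\end{proof}

\subsection{The approximate inverse}

Assume in addition that
\begin{equation}\label{error}
\mR(u,\mu,\e)\equiv r,\qquad r\ \text{real, even and travelling},\qquad \|r\|_{\rho,0}\le\Delta\le1 .
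\end{equation}
We write $f=O(\Delta^n)$ if $\|f\|_{\rho-\delta,0}\le C\delta^{-\tp}\Delta^n$ for all $\delta\in(0,\rho/2]$, where $C$ and $\tp$ depend only on the fixed data. For functions of $\ph$ alone we use $|\cdot|_{\rho-\delta}$ instead. By Lemmas \ref{lem:norms} and \ref{lem:coef}, these classes are stable under derivatives, $D^{-1}$, integration in $y$, and multiplication by $y$ and by the coefficients in \eqref{defM}. Moreover $v_j,F_i=O(1)$, and $O(\Delta^n)\,O(\Delta^{n'})=O(\Delta^{n+n'})$.

\begin{lemma}\label{lem:iso}
One has $\mM v_j\equiv r_j$ with $r_j=O(\Delta)$. Furthermore $\mN_j^\natural=O(\Delta)$ and $\mW(v_k,v_j)=O(\Delta)$.
\end{lemma}

\begin{proof}
Since $v_j\cdot\nabla X=\pa_{\ph_j}u$, we have $\delta R[v_j]=\pa_{\ph_j}\mR\equiv\pa_{\ph_j}r$. In Lemma \ref{lem:lin}, $\tilde q=\e D^{-1}\curl r=O(\Delta)$. So we can take $r_j:=\pa_{\ph_j}r-D(\tilde q\,\iota_{v_j}\vol)$. By \eqref{circ} and \eqref{green},
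\[
D\mN_j^\natural=r_j^\natural,\qquad D\mW(v_k,v_j)=\int\big(r_j(v_k)-r_k(v_j)\big)dy .
\]
The form $\mN_j$ is even, so $\mN_j^\natural$ has zero mean by Lemma \ref{lem:forms}$(ii)$. The function $\mW(v_k,v_j)$ is odd, so it has zero mean too. Apply $D^{-1}$.
\end{proof}

\begin{proposition}\label{prop:approx}
If $\kappa_0$ is small, there exist a real, even, divergence-free travelling field $\hat\eta=O(\Delta)$ and a vector $\hat\mu\in\R^\nu$ with $|\hat\mu|\lesssim\Delta$ such that
\[
r+\delta R[\hat\eta]+\sum_i\hat\mu_iF_i\equiv O(\Delta^2).
\]
\end{proposition}

\begin{proof}
{\sc Step 1: the correction.} Put $\hat r:=r+\sum_i\hat\mu_iF_i$, and let $(\eta,e,\lambda)$ be the solution of \eqref{sys} with datum $\bd(\hat r)$. By Proposition \ref{prop:sys}, the mean $\bar e$ is an affine function of $\hat\mu$. Its linear part is $O(\kappa_0)$-close to the invertible matrix \eqref{jac}, and its constant term is $\lesssim\Delta$. So there is $\hat\mu$ with $|\hat\mu|\lesssim\Delta$ such that $\bar e=0$. Then $\hat r,\eta,e,\lambda$ are $O(\Delta)$. Define
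\[
a_j:=D^{-1}e_j,\qquad \hat\eta:=\eta+\sum_ja_jv_j .
\]
The $a_j$ are odd and have Fourier support in $\mZ$. Hence $\hat\eta$ is even, travelling, divergence-free and $O(\Delta)$. By \eqref{leib}, \eqref{sysa} and Lemma \ref{lem:iso},
\begin{equation}\label{almost}
\mM\hat\eta+\hat r+\sum_j\lambda_j\Xi_j\equiv\sum_j\big(a_jr_j+e_j\mN_j^\natural\big)=O(\Delta^2).
\end{equation}

\noindent
{\sc Step 2: $\lambda$ is quadratically small.} From the definitions and Lemma \ref{lem:iso},
\[
\mW(v_k,\hat\eta)=\Theta_k(\eta,e)-\int\mN_k^\natural(\eta)\,dy+\sum_ja_j\mW(v_k,v_j)=\Theta_k(\eta,e)+O(\Delta^2).
\]
Evaluate \eqref{almost} on $v_k$ and integrate in $y$. By \eqref{green} and $\int r_k(\hat\eta)\,dy=O(\Delta^2)$, we get
\[
D\Theta_k(\eta,e)+\int\hat r(v_k)\,dy+\sum_j\lambda_j\int\Xi_j(v_k)\,dy=O(\Delta^2).
\]
The function $\int\hat r(v_k)\,dy$ is odd, so it has zero mean. By \eqref{sysb} and \eqref{datum}, the first two terms therefore cancel after applying $\Pi_\mZ$. Thus $\mathcal C\lambda=O(\Delta^2)$, where
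\[
(\mathcal C\lambda)_k:=\Pi_\mZ\sum_j\lambda_j\int\Xi_j(v_k)\,dy .
\]
At the unperturbed point, $\int\Xi_k(v_k^0)\,dy=-\pi m_k\la\psi_k,\psi_k\ra\ne0$. For $j\ne k$, the integral $\int\Xi_j(v_k^0)\,dy$ is a multiple of $\cos(\ph_j-\ph_k)$. Its contribution is annihilated by $\Pi_\mZ$, because $\mZ+\te_j$ and $\mZ+\te_k$ are disjoint. So $\mathcal C$ is within $O(\kappa_0)$ of an invertible constant diagonal matrix, as an operator for each norm $|\cdot|_{\rho'}$. It follows that $\lambda=O(\Delta^2)$.

By Lemma \ref{lem:lin}, $\delta R[\hat\eta]\equiv\mM\hat\eta+O(\Delta^2)$. The claim now follows from \eqref{almost}.
\end{proof}

\section{The Nash-Moser iteration}\label{sec:NM}

We update $X$ by composing it with area-preserving flows, so that incompressibility holds exactly at every step.

\begin{lemma}\label{lem:step}
There are constants $C_*,\tp\ge1$ with the following property. Assume \eqref{ansatz} and \eqref{error}, and let $\delta\in(0,\rho/2]$ satisfy $C_*\delta^{-\tp}\Delta\le1$. Then there exist a symmetric area-preserving map $y+\e u_+$, a vector $\mu_+$, and a real even travelling form $r_+\equiv\mR(u_+,\mu_+,\e)$ such that
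\[
\|u_+-u\|^*_{\rho-\delta}+|\mu_+-\mu|\le C_*\delta^{-\tp}\Delta,\qquad \|r_+\|_{\rho-\delta,0}\le C_*\delta^{-\tp}\Delta^2 .
\]
\end{lemma}

\begin{proof}
Take $\hat\eta,\hat\mu$ from Proposition \ref{prop:approx}. Let $\Phi(\ph,\cdot)$ be the time-one flow of $\e\hat\eta(\ph,\cdot)$. Set $y+\e u_+:=X\circ\Phi$ and $\mu_+:=\mu+\hat\mu$. With $\hat u:=\hat\eta\cdot\nabla X=O(\Delta)$, the Lie series for the composition is
\begin{equation}\label{lie}
u_+=u+\hat u+\sum_{k\ge1}\frac{\e^k}{(k+1)!}(\hat\eta\cdot\nabla)^k\hat u .
\end{equation}
Apply Lemma \ref{lem:norms}$(iii)$ $k$ times, with steps $\delta/(4k)$. Since $k^k\le e^kk!$, the $k$-th term has $\|\cdot\|_{\rho-\delta/2,0}$-norm at most
\[
\big(C\delta^{-1}|\hat\eta|_{\rho-\delta/4,0}\big)^k\,\|\hat u\|_{\rho-\delta/4,0}.
\]
For $C_*,\tp$ large, the quantity in parentheses is at most $1/2$. So the series converges for all flow times $t\in[0,1]$. The corresponding series $X_t$ solves $\pa_tX_t=\e\hat\eta\cdot\nabla X_t$ with $X_0=X$, which justifies \eqref{lie}. One more application of Lemma \ref{lem:norms}$(iii)$ gives the bound on $u_+-u$, and also
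\[
\|u_+-u-\hat u\|^*_{\rho-\delta}\lesssim\delta^{-\tp}\Delta^2 .
\]
Now $\pa_u\mR[\hat u]=\delta R[\hat\eta]$. By Taylor's formula and Lemma \ref{lem:coef}, $\mR(u_+,\mu_+,\e)$ differs from $\mR(u,\mu,\e)+\delta R[\hat\eta]+\sum_i\hat\mu_iF_i$ by a form of norm $\lesssim\delta^{-2\tp}\Delta^2$. We conclude by Proposition \ref{prop:approx}, after enlarging $C_*$ and $\tp$. All the forms that make up $r_+$ are real, even and travelling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kam}]
Let $y+\e u_0$ be the time-one flow of $\e\eta_0$, and let $\mu^{(0)}:=0$. The series \eqref{lie}, with $u=0$ and $\hat\eta=\eta_0$, gives $\|u_0-\eta_0\|^*_{\rho_0}\lesssim\e$. By Lemma \ref{lem:lin} and \eqref{M0}, $\mR(\eta_0,0,0)\equiv\mM_0\eta_0\equiv0$. Hence, by Lemma \ref{lem:coef}, \eqref{error} holds at the radius $\rho_0$ with $\Delta_0=C\e$.

Define $\delta^{(n)}:=2^{-n-2}\rho_0$ and $\rho^{(n+1)}:=\rho^{(n)}-\delta^{(n)}$, with $\rho^{(0)}:=\rho_0$. Then $\rho^{(n)}>\rho_0/2$ for all $n$. Set also
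\[
\Delta_{n+1}:=C_*(\delta^{(n)})^{-\tp}\Delta_n^2,\qquad z_n:=2^\tp C_*(\delta^{(n)})^{-\tp}\Delta_n .
\]
One has $z_{n+1}=z_n^2$ and $z_0\lesssim\e$. For small $\e$ it follows that $z_n\le1$ and $\sum_nz_n\lesssim\e$.

We apply Lemma \ref{lem:step} inductively. The $n$-th correction is at most $z_n$, so \eqref{ansatz} holds at every step if $\e$ is small. The sequence $(u_n,\mu^{(n)})$ converges to some $(u,\mu)$ with $\|u-\eta_0\|^*_{\rho_0/2}+|\mu|\lesssim\e$. The limit map is symmetric and area-preserving. Since $\Delta_n\to0$, we have $\curl\mR(u,\mu,\e)=0$.
\end{proof}

\section{Non-degenerate profiles}\label{sec:profiles}

Let $J$ be an admissible profile. For each of its Kelvin waves, set $c_j:=\om_j/m_j>0$ and
\[
\Lambda_j:=(c_j-J)\,w'\,(\psi_j^2)'-Jw''\psi_j^2 .
\]
The derivatives of $\beta$ and $S$ in the direction $Q\in\mG$ are $(Qw')'$ and $(JQ)'w'$. Integrating by parts and using $\psi_j(0)=0$, we find
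\begin{equation}\label{var}
\frac d{d\mu}\Big|_{\mu=0}\la P_{J+\mu Q}(\om_j,m_j)\psi_j,\psi_j\ra=m_j^2\la Q,\Lambda_j\ra .
\end{equation}
A linear combination $\Lambda$ of the $\Lambda_j$ that annihilates $\mG$ is zero. Indeed, the Laplace transform of $(1+2s)\Lambda$ then vanishes to infinite order at $1$. Note also that $J_*:=J(-1/2)=(1-\kappa)^{-1}$ does not depend on the term $Q$ in \eqref{profile}.

\begin{lemma}\label{lem:indep}
$(i)$ Each $\Lambda_j$ is nonzero. If $j\ne k$ and $c_j=c_k$, then $\Lambda_j,\Lambda_k$ are linearly independent.

$(ii)$ The $\psi_j$ with a given value of $m_j$ are linearly independent.

$(iii)$ If the $c_j$ are pairwise distinct and different from $2J_*/3$, then $\Lambda_1,\dots,\Lambda_\nu$ are linearly independent.
\end{lemma}

\begin{proof}
$(i)$ Let $c:=c_j=c_k$. Suppose that a combination $\Psi$ of $\psi_j^2,\psi_k^2$ satisfies $(c-J)w'\Psi'=Jw''\Psi$. For large $s$ this reads $\Psi'=O(s^{-2})\Psi$, so $\Psi$ either has a nonzero limit or vanishes for large $s$. Since $\Psi$ decays, it vanishes for large $s$. This is impossible for $\Psi=\psi_j^2$. For $j\neq k$, a nontrivial combination would make $\psi_j$ and $\psi_k$ proportional on an interval. Subtracting their equations would then give $m_j=m_k$, and so $j=k$.

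$(ii)$, $(iii)$ One has $\psi_j=s^{m_j/2}\tilde\psi_j$, with $\tilde\psi_j$ analytic on $(-1/2,\infty)$. So $\psi_j^2$ and $\Lambda_j$ are analytic on this interval, and linear relations extend to it. On $(-1/2,0)$ the function $|s|^{m_j/2}\tilde\psi_j$ solves \eqref{defP}.

Put $t:=1+2s$. As $t\to0$ we have $w'=-2t^{-2}$, $w''=8t^{-3}$, $\beta=8J_*t^{-3}+O(t^{-2})$ and $S=O(t^{-2})$. Thus \eqref{defP} takes the form
\[
\pa_t^2\psi-\big(t^{-1}+O(1)\big)\pa_t\psi-\big(2J_*c_j^{-1}+O(t)\big)t^{-2}\psi=0 .
\]
The point $t=0$ is regular singular, and its exponents are the two distinct real roots of
\begin{equation}\label{indicial}
\varkappa(\varkappa-2)=2J_*/c_j .
\end{equation}
Hence $\psi_j^2\sim C_jt^{2\varkappa_j}$, where $C_j\ne0$ and $\varkappa_j\ne0$ is one of these roots. This asymptotic formula can be differentiated. By \eqref{indicial}, $\varkappa_j$ determines $c_j$. Different waves with the same $m_j$ have different $c_j$, hence different exponents, and $(ii)$ follows.

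Using \eqref{indicial} to eliminate $J_*$, we compute the leading coefficient of $\Lambda_j$:
\[
\lim_{t\to0}t^{3-2\varkappa_j}\Lambda_j=-8C_j\big(c_j\varkappa_j-J_*(\varkappa_j-1)\big)=4C_jc_j\varkappa_j^2(\varkappa_j-3).
\]
It vanishes only if $\varkappa_j=3$, which forces $c_j=2J_*/3$. Under the assumptions of $(iii)$, the $\Lambda_j$ are therefore asymptotic to nonzero multiples of distinct powers of $t$, so they are independent.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:profiles}]
We may assume $N\ge3$. All perturbations below are small and lie in finite-dimensional subspaces of $\mG$. They preserve admissibility.

\smallskip\noindent
{\sc Step 1: many waves.} For $J=(1+2\kappa s)^{-1}$ one has $J\ge w$ and
\[
S=4\kappa J^3w^2,\qquad \beta=8Jw^3+4\kappa J^2w^2,
\]
so $J$ is admissible. Fix a real nonzero $\psi\in C_c^\infty(0,\infty)$. At $\kappa=0$ we have $S=0$ and $\beta>0$. So there is a small $\sigma_*>0$ such that $\la P(\sigma_*,m)\psi,\psi\ra<0$ for $1\le m\le N$. We fix $\kappa>0$ so small that these inequalities persist; they also persist under small perturbations of $J$.

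For large $\sigma$ the form $P(\sigma,m)$ is coercive. Hence the bottom of its spectrum relative to $l_m$ vanishes at some $\sigma>\sigma_*$. By the Fredholm property this is a Kelvin wave. So $J$ and all nearby profiles have at least $N$ waves.

\smallskip\noindent
{\sc Step 2: simple waves.} Perturb $J$ in a finite-dimensional subspace of $\mG$, with coordinates $\mu$. By Lemma \ref{lem:kelvin}, the waves of the perturbed profile lie near those of $J$. Near $(m_j,\om_j)$ they are the zeros of an analytic function $\mathcal E_j(\sigma,\mu)$, namely the simple eigenvalue of $P(\sigma,m_j)$ close to zero, relative to $l_{m_j}$.

By \eqref{var} and Lemma \ref{lem:indep}$(i)$, we can choose the subspace so that $\nabla_\mu\mathcal E_j(\om_j,0)\ne0$ for all $j$. The zero sets of the $\mathcal E_j$ are then manifolds. Apply Sard's theorem to their projections on $\mu$. For almost every small $\mu$ we get $\pa_\sigma\mathcal E_j\ne0$ at every zero, which means that all the waves are simple. We replace $J$ by such a profile.

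\smallskip\noindent
{\sc Step 3: independent frequencies.} Under further small perturbations, the number of waves and the $m_j$ are constant, and the $c_j$ are analytic in $\mu$. By \eqref{jac} and \eqref{var}, the differential of $c_j$ is a nonzero multiple of $\la\cdot,\Lambda_j\ra$. Consider the functions $c_j-c_k$, $j\ne k$, and $c_j-2J_*/3$. By Lemma \ref{lem:indep}$(i)$, for a large enough subspace each of them is either nonzero at $\mu=0$ or has a nonzero differential there. So a small perturbation makes all of them nonzero.

Then Lemma \ref{lem:indep}$(iii)$ shows that the functionals $\la\cdot,\Lambda_j\ra$ are independent on $\mG$. Hence there are $Q_1,\dots,Q_\nu$ for which the matrix \eqref{jac} is invertible.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Take a profile from Proposition \ref{prop:profiles}, together with its family $J_\mu$. For $\mu$ in a small ball, $J_\mu$ is non-degenerate and has the same $\nu$ and $m_j$. The map from $\mu$ to the frequency vector of $J_\mu$ is a diffeomorphism of this ball onto an open set $\Omega$. Given a Diophantine $\om\in\Omega$, we rename as $J$ the profile with frequency vector $\om$. We apply Theorem \ref{thm:kam} to it, and we set $J_\e:=J_\mu$ for the value of $\mu$ that the theorem provides.

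\smallskip\noindent
{\sc The Eulerian solution.} The map $X$ is analytic and $|\nabla X-I|\lesssim\e$. So $X(\ph,\cdot)$ is a diffeomorphism of $\R^2$, and its inverse is analytic in all variables. Define
\begin{equation}\label{defU}
U_\e(\ph,x):=\big(\Rot_{x_3}(DX-GX^\bot),\,-G\big)(\ph,y),\qquad\text{where }X(\ph,y)=\Rot_{-x_3}x'.
\end{equation}
This field is analytic, and \eqref{defR} gives $U_\e\cdot\xi=J_\e(|y|^2/2)$. Fix $\ph$. The flow of $U_\e(\ph+\om t,\cdot)$, in the labels $(y,z_0)\in\R^2\times\T$, is
\[
\Psi_t(y,z_0)=\big(\Rot_zX(\ph+\om t,y),\,z\big),\qquad z:=z_0-\int_0^tG(\ph+\om t',y)\,dt'.
\]
It is the composition of $(y,z_0)\mapsto(X,z)$ and $(X,z)\mapsto(\Rot_zX,z)$, both of which preserve volume. Hence $\dv U_\e=0$.

Let $U_\e^\flat:=U_\e\cdot dx$. Then $\Psi_t^*U_\e^\flat=\varpi+J_\e\,dz$. Since $R$ is closed, $R=d\Phi$ with $\Phi(\ph,y):=\int_0^1R(\ph,ty)(y)\,dt$. Therefore
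\[
\Psi_t^*\Big((\pa_tU_\e+U_\e\cdot\nabla U_\e)^\flat+\tfrac12d|U_\e|^2\Big)=\pa_t\Psi_t^*U_\e^\flat=D\varpi-J_\e\,dG=d(\Phi-J_\e G).
\]
So \eqref{euler} holds with $p_\e:=\frac12|U_\e|^2+J_\e G-\Phi$, evaluated at the label $y$ of \eqref{defU}. The pressure is analytic. It is bounded because $|R|\lesssim\la y\ra^{-7}$. This proves $(i)$.

\smallskip\noindent
{\sc The expansion.} For $X=y$, formula \eqref{defU} gives $U_{J_\e}$, which belongs to every $H^k$. Every derivative of $u-\eta_0$ is bounded by a constant times $\e\,e^{-\rho\la y\ra/2}$, and $|\mu|\lesssim\e$. Taylor's formula in \eqref{defU} thus gives the expansion in $(iii)$, and it shows that $\ph\mapsto U_\e(\ph,\cdot)$ is smooth with values in $H^k$.

The first-order term is linear in $\eta_0$, so it has the stated dependence on the angles. Subtract the equation of $U_{J_\e}$ from that of $U_\e$, divide by $\e$, and let $\e\to0$. This shows that each $e^{\ii\om_jt}V_j$ solves the linearized equation.

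\smallskip\noindent
{\sc The embedding.} From $U_\e\cdot\xi=J_\e(|y|^2/2)$ we get, with $s=|x'|^2/2$,
\[
\frac{U_\e\cdot\xi-J_\e(s)}{\e}=-J'(s)\sum_jm_j\psi_j(s)\cos\big(\ph_j+m_j(\vartheta-x_3)\big)+O(\e)
\]
in $C^1\big(\T^\nu,L^2(\{|x'|<1\})\big)$. The function $J'$ never vanishes, because $S>0$. By Lemma \ref{lem:indep}$(ii)$ and analyticity, the main term is the image of the standard torus in $\mathbb C^\nu$ under an injective real-linear map. In particular $V_j\ne0$.

A $C^1$-small perturbation of an embedding of a compact manifold is an embedding. Since $U\mapsto U\cdot\xi$ is a bounded linear map from $H^k$ to $L^2(\{|x'|<1\})$, statement $(ii)$ follows for small $\e$. \qed

\appendix
\section{Appendix}

Here we prove the analytic estimate used above. The point is that it is uniform in $\sigma$ and $m$.

\begin{lemma}\label{lem:analytic}
Let $J$ be admissible. There are $\rho_1\in(0,1/16]$ and $C>0$ with the following property. Let $\sigma\in\R\setminus\{0\}$, $m\in\Z\setminus\{0\}$ and $0<\rho\le\rho_1$. If $\chi=\psi(s)e^{\ii mb}$, with $\psi\in\mH$, solves
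\[
-\sigma^2\dv(K\nabla\chi)-\sigma m\beta\chi+m^2S\chi=\sigma\curl f+mf_0\qquad\text{in }\R^2,
\]
then
\[
|\sigma|\,\|\nabla\chi\|_{\rho,-1}+|m|\,\|\chi\|_{\rho,-5}\le C\big(\|f\|_{\rho,1}+\|f_0\|_{\rho,5}+E(\psi)^{1/2}\big).
\]
\end{lemma}

A solution in $\mH$ of the radial equation does solve this equation on all of $\R^2$. Indeed, the component of angular momentum $-m$ of any test function has its radial factor in $\mH$.

\begin{proof}
We may assume that the right side is finite. Then $\chi$ is smooth, by elliptic regularity. Let $W:=\min\{e^{\rho\la y\ra},n\}$, where $n\ge1$ will tend to infinity. Denote by $\|\cdot\|$ the norm of $L^2(\R^2)$, and set
\[
\mathsf e(\phi)^2:=\sigma^2\|WK^{1/2}\nabla\phi\|^2+m^2\|WS^{1/2}\phi\|^2,\qquad \mathsf h(\phi):=|\sigma|\,\|Ww^{1/2}\phi\| .
\]
Suppose that $\phi$ is smooth, that $\mathsf h(\phi)<\infty$, and that $-\sigma^2\dv(K\nabla\phi)+m^2S\phi=\sigma\dv F+mF_0$. Test this equation with the complex conjugate of $W^2\phi$, times the square of a radial cutoff at radius $L$. The matrix $K$ equals $w$ on radial vectors, and $|\nabla W|\le\rho W$. So the derivatives of the weight and of the cutoff contribute at most $C(\rho+L^{-1})\mathsf h(\phi)$. Letting $L\to\infty$, we get
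\begin{equation}\label{basic}
\mathsf e(\phi)\lesssim\|WK^{-1/2}F\|+\|Ww^{-5/2}F_0\|+\rho\,\mathsf h(\phi).
\end{equation}

Write $\mathsf e_\alpha:=\mathsf e(\pa^\alpha\chi)$ and $\mathsf h_\alpha:=\mathsf h(\pa^\alpha\chi)$. We have $|K^{1/2}\nabla\phi|^2=w(|\nabla\phi|^2+|\pa_b\phi|^2)$ and $|m|\ge1$. Hence
\begin{equation}\label{hardy}
\mathsf h_0\le\mathsf e_0,\qquad \mathsf h_\alpha\le\mathsf e_{\alpha'}\quad\text{if }\alpha'\le\alpha,\ |\alpha'|=|\alpha|-1 .
\end{equation}
The bilinear form of $K$ is $w\big(k\cdot k'+(y^\bot\cdot k)(y^\bot\cdot k')\big)$. So \eqref{symb} implies $|K^{-1/2}(\pa^\alpha K)K^{-1/2}|\le C^{|\alpha|+1}\alpha!$. It also implies
\[
w^{-5/2}|\pa^\alpha S|\le C^{|\alpha|+1}\alpha!\,S^{1/2},\qquad w^{-5/2}|\pa^\alpha\beta|\le C^{|\alpha|+1}\alpha!\,w^{3/2}.
\]
Differentiate the equation, treating $\sigma$ and $m$ as constants. Move the term with $\beta$ and all commutators to the right side, and apply \eqref{basic} to $\pa^\alpha\chi$. This gives
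\begin{equation}\label{rec}
\mathsf e_\alpha\lesssim d_\alpha+\sum_{0\ne\alpha'\le\alpha}\frac{\alpha!\,C^{|\alpha'|}}{(\alpha-\alpha')!}\big(\mathsf e_{\alpha-\alpha'}+\mathsf h_{\alpha-\alpha'}\big)+\rho\,\mathsf h_\alpha+|\sigma|\,\|Ww^{3/2}\pa^\alpha\chi\|,
\end{equation}
where $d_\alpha:=\|W\la y\ra\pa^\alpha f\|+\|W\la y\ra^5\pa^\alpha f_0\|$. Since $W$ is bounded, $\mathsf e_0$ is finite. By \eqref{hardy} and induction on $|\alpha|$, every $\mathsf e_\alpha$ is finite.

For $\alpha\ne0$, the last term in \eqref{rec} is at most $\mathsf h_\alpha$. For $\alpha=0$, splitting the plane at $|y|=L$ shows that it is at most $L^{-2}\mathsf e_0+C_LE(\psi)^{1/2}$.

Let $\mathsf S_k:=\sum_{|\alpha|\le k}\rho^{|\alpha|}\mathsf e_\alpha/\alpha!$. By \eqref{hardy}, $\sum_{0<|\alpha|\le k}\rho^{|\alpha|}\mathsf h_\alpha/\alpha!\le2\rho\,\mathsf S_k$. Multiply \eqref{rec} by $\rho^{|\alpha|}/\alpha!$ and sum over $|\alpha|\le k$. For small $\rho$ we obtain
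\[
\mathsf S_k\le C\big(\|f\|_{\rho,1}+\|f_0\|_{\rho,5}\big)+C_LE(\psi)^{1/2}+C(\rho+L^{-2})\,\mathsf S_k .
\]
Fix $L$ large and $\rho_1$ small, so that the last term is absorbed. Then let $n\to\infty$ and $k\to\infty$. Since $K\ge wI$ and $S\gtrsim w^5$, the claim follows.
\end{proof}

\end{document}
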